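# A unique predual need not be strongly unique

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a separable Banach space that has a unique isometric predual but not a strongly unique one. This answers negatively the question whether the two notions coincide. The example is an arbitrarily small renorming of $\ell_1$ with exactly two preduals, which are isometric to each other. More generally, we realize any finite number of preduals, distributed into isometry classes in any prescribed way. The scalar field $\mathbb K$ may be $\mathbb R$ or $\mathbb C$.

## 1. Introduction

A *concrete predual* of a Banach space $Z$ is a closed subspace $F\subset Z^*$ such that the evaluation map $Z\to F^*$ is a surjective isometry. Every Banach space whose dual is isometric to $Z$ is isometric to a concrete predual of $Z$. A dual space $Z$ has

- a *unique predual* if all its concrete preduals are isometric;
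- a *strongly unique predual* if it has only one concrete predual.

The second property says that every isometry of $Z$ onto a dual space is weak\* continuous. Both notions are treated in Godefroy's 1989 survey [7].

**Problem.** Is every unique predual strongly unique?

The problem is recorded as open in the introductions of two papers of September 2026, by Aliaga and Vico [2] and by Aliaga, Cúth and Vico [1].

### Previous results

Strong uniqueness has been proved for many classes of preduals:

- preduals of von Neumann algebras (Sakai), spaces with the Radon–Nikodým property (Godefroy), and spaces with property (X) (Godefroy and Talagrand), for which see [7];
- separable $L$-embedded spaces (Pfitzner [11]);
- the natural preduals of BMO, the Bloch space and other spaces defined by oscillation (Perfekt [10]);
- preduals of free semigroup algebras (Davidson and Wright [5]);
- all real Lipschitz-free spaces (Aliaga, Cúth and Vico [1], following Weaver [13]).

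See also Brown and Ito [4]. The standard example without a strongly unique predual is $\ell_1$. It fails uniqueness as well, since $c_0$ and $c$ are not isometric. No example separating the two properties was known.

### New results

**Theorem 1.** *Let $n_1,\dots,n_r$ be positive integers and let $\varepsilon>0$. There is a norm $|||\cdot|||$ on $\ell_1$, with*
$$(1+\varepsilon)^{-1}\|z\|_1\le |||z|||\le \|z\|_1,$$
*for which $\ell_1$ has exactly $n_1+\dots+n_r$ concrete preduals. They form $r$ isometry classes, of sizes $n_1,\dots,n_r$. Preduals in different classes are not even isomorphic.*

**Corollary 2.**

1. *There is a separable Banach space whose predual is unique but not strongly unique.*
2. *There is a separable Banach space with exactly two preduals up to isometry, all of whose surjective linear self-isometries are weak\* continuous for both preduals.*

*Proof.* For (1), take $r=1$ and $n_1=2$. For (2), take $r=2$ and $n_1=n_2=1$. A surjective self-isometry permutes the concrete preduals and preserves their isometry classes, so it fixes both. ∎

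### Method

The proof has two parts.

In Section 3 we use the central idea of Perfekt [10]. A space normed by $\sup_{L\in\mathcal L}\|Lx\|$ embeds isometrically into a space of bounded vector-valued functions on $\mathcal L$. Each functional then splits into a measure on $\mathcal L$ and a singular part, which annihilates the "little" space where $Lx\to0$ at infinity. In [10] this method gives biduality, distance formulas and strong uniqueness.

We apply it to several preduals at once. We choose $\mathcal L$ so that each predual lies in the little space, and the resulting formula for the dual ball does not depend on the predual. This gives a renorming that keeps exactly those preduals for which a prescribed countable family of subspaces is weak\* closed. We detect these subspaces by intersections of balls, a familiar device in the subject [8, 13]. Selecting preduals by imposing weak\* continuity of additional maps is also familiar for Banach algebras; see [6].

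In Sections 4 and 5 we construct countably many subspaces of $\ell_1$ that are simultaneously weak\* closed for exactly a prescribed finite number of preduals. Any further predual would produce, through the law of large numbers, a bounded set with no small weak\* slices. This is impossible in a separable dual.

## 2. Standard facts

We write $B_Z$ for the closed unit ball of $Z$. Let $F$ be a concrete predual of $Z$, with weak\* topology $\sigma(Z,F)$.

**(P1)** If $F\subset F'$ and $F'$ is also a concrete predual of $Z$, then $F=F'$. This follows from the Hahn–Banach theorem.

**(P2)** A subspace $Y\subset Z$ is weak\* closed if and only if $B_Y$ is weak\* compact (Krein–Šmulian). In that case $F|_Y=\{f|_Y:f\in F\}$ is a concrete predual of $Y$, and it induces the relative weak\* topology.

**(P3)** A linear functional with weak\* closed kernel belongs to $F$. A bounded operator between dual spaces is weak\* continuous if its graph is closed for the product of the weak\* topologies. Indeed, it is continuous on the ball by compactness, and Krein–Šmulian applies. In particular, a bounded projection with weak\* closed range and kernel is weak\* continuous.

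**(P4)** Suppose $Z$ is separable. Then $F$ is separable, so $B_Z$ is weak\* metrizable. Moreover, every nonempty bounded set $S\subset Z$ has nonempty slices
$$\{z\in S:\operatorname{Re}f(z)>t\},\qquad f\in F,\ t\in\mathbb R,$$
of arbitrarily small norm diameter. See [9] or [12, Theorems 2.12 and 2.32].

If $g$ is a surjective linear isometry of $Z$, then $gF=\{f\circ g^{-1}:f\in F\}$ is a concrete predual isometric to $F$.

A countable compact Hausdorff space $\Gamma$ is metrizable and zero-dimensional, and it has only countably many clopen sets. Every measure on it is atomic, so $C(\Gamma)\subset\ell_\infty(\Gamma)$ is a concrete predual of $\ell_1(\Gamma)$. We regard elements of $\ell_1(\Gamma)$ as measures, and write $\delta_\gamma$ for a point mass and $\phi_*$ for push-forward by a map $\phi$.

## 3. A renorming that selects preduals

Let a finite group $G$ act by linear isometries on a Banach space $Z$. Let $\mathcal Y$ be a countable $G$-invariant family of closed subspaces of $Z$. Call a concrete predual $F$ *admissible* if every member of $\mathcal Y$ is $\sigma(Z,F)$-closed.

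**Proposition 3.** *Suppose that an admissible predual exists, and let $\varepsilon>0$. There are $d\ge1$ and a norm on $\widetilde Z=Z\oplus\mathbb K^d$ with the following properties.*

1. $(1+\varepsilon)^{-1}(\|z\|+\|u\|_1)\le|||(z,u)|||\le\|z\|+\|u\|_1$.
2. *The concrete preduals of $\widetilde Z$ are exactly the subspaces $F\oplus\mathbb K^d$ of $\widetilde Z^*$ with $F$ admissible.*
3. *For admissible $F$ and $g\in G$, the preduals $F\oplus\mathbb K^d$ and $gF\oplus\mathbb K^d$ are isometric.*

*Proof.* We may assume that $Z\in\mathcal Y$. Enumerate $\mathcal Y$ as $Y_1,Y_2,\dots$, allowing repetitions. Put $d=2|G|$, and choose $0<a\le1$ and $1<q<\infty$ with
$$(1+a)d^{1-1/q}\le1+\varepsilon.$$
Let $U$ be $\mathbb K^d=\mathbb K^G\otimes\mathbb K^2$ with the $\ell_q$ norm, and let $H=U^*$.

For $\lambda=(m,g)\in\mathcal L:=\{1,2,\dots\}\times G$, put
$$Y_\lambda=gY_m,\qquad a_\lambda=\frac am,\qquad p_\lambda=e_g\otimes\frac{(1,m)}{\|(1,m)\|_q}.$$
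The $p_\lambda$ are pairwise non-proportional unit vectors. Choose $h_\lambda\in H$ with $\|h_\lambda\|=h_\lambda(p_\lambda)=1$. Strict convexity of $U$ gives
$$|h_\lambda(p_\kappa)|<1\qquad(\kappa\ne\lambda).\tag{1}$$

Let $\mathbf B\subset Z\oplus U$ consist of all vectors
$$\Big(z+\sum_\lambda a_\lambda y_\lambda,\ \ u+\sum_\lambda c_\lambda p_\lambda\Big),\tag{2}$$
where $z\in Z$, $u\in U$, $y_\lambda\in Y_\lambda$, $c_\lambda\in\mathbb K$ and
$$\|z\|+\|u\|_q+\sum_\lambda\max\{\|y_\lambda\|,|c_\lambda|\}\le1.\tag{3}$$
This definition does not refer to any predual.

**Step 1: $\mathbf B$ is a dual ball for every admissible $F$.**

Put $R_\lambda=(F|_{Y_\lambda})\oplus_1\mathbb K$. By admissibility and (P2), $R_\lambda^*=Y_\lambda\oplus_\infty\mathbb K$. Define
$$L_\lambda:F\oplus H\to R_\lambda,\qquad L_\lambda(f,h)=\big(a_\lambda f|_{Y_\lambda},\,h(p_\lambda)\big).$$
Let $X_F$ be $F\oplus H$ with the norm
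$$\|(f,h)\|=\max\Big\{\|f\|,\ \|h\|,\ \sup_\lambda\|L_\lambda(f,h)\|\Big\}.$$
This norm lies between $\max\{\|f\|,\|h\|\}$ and $(1+a)\max\{\|f\|,\|h\|\}$. Thus $X_F^*=Z\oplus U$ as a vector space. We claim that $B_{X_F^*}=\mathbf B$.

The vector (2) acts on $(f,h)$ as
$$f(z)+h(u)+\sum_\lambda\big\langle (y_\lambda,c_\lambda),L_\lambda(f,h)\big\rangle,$$
so (3) gives $\mathbf B\subset B_{X_F^*}$.

For the converse, let $R_\infty$ and $R_0$ be the $\ell_\infty$-sum and the $c_0$-sum of the spaces $R_\lambda$. Following [10], use the isometric embedding
$$X_F\to F\oplus_\infty H\oplus_\infty R_\infty,\qquad (f,h)\mapsto\big(f,h,(L_\lambda(f,h))_\lambda\big).$$
By Hahn–Banach, an element of $B_{X_F^*}$ is the restriction of a triple $(z,u_0,\psi)\in Z\oplus U\oplus R_\infty^*$ with
$$\|z\|+\|u_0\|_q+\|\psi\|\le1.$$

The restriction of $\psi$ to $R_0$ is given by an absolutely summable family $(y_\lambda,c_\lambda)\in R_\lambda^*$. This family defines a functional $\psi_0$ on $R_\infty$, and $\psi_s=\psi-\psi_0$ annihilates $R_0$. We have
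$$\|\psi\|=\sum_\lambda\max\{\|y_\lambda\|,|c_\lambda|\}+\|\psi_s\|.$$
To see the nontrivial inequality, test $\psi$ on a vector that almost norms $\psi_0$ on a large finite set of coordinates, and agrees off that set with a vector almost norming $\psi_s$.

Since $a_\lambda\to0$, the family $(L_\lambda(f,0))_\lambda$ belongs to $R_0$. Hence
$$\big|\psi_s\big((L_\lambda(f,h))_\lambda\big)\big|=\big|\psi_s\big((L_\lambda(0,h))_\lambda\big)\big|\le\|\psi_s\|\,\|h\|.$$
The singular part therefore acts as $(f,h)\mapsto h(u_1)$ for some $u_1\in U$ with $\|u_1\|_q\le\|\psi_s\|$. Taking $u=u_0+u_1$ gives a representation (2) satisfying (3). This proves the claim.

Thus $\mathbf B$ is the unit ball of a norm $|||\cdot|||$ on $\widetilde Z$, and $F\oplus H$ is a concrete predual for every admissible $F$. By duality,
$$(1+a)^{-1}(\|z\|+\|u\|_q)\le|||(z,u)|||\le\|z\|+\|u\|_q.$$
Property 1 follows from the choice of $a$ and $q$.

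**Step 2: there are no other preduals.**

We have $B_Z\times\{0\}\subset\mathbf B\subset B_Z\times B_U$, so $|||(z,0)|||=\|z\|$. We claim that
$$\mathbf B\cap\big(\mathbf B+(0,2p_\lambda)\big)=(a_\lambda B_{Y_\lambda})\times\{p_\lambda\}.\tag{4}$$
The inclusion $\supset$ holds because $(a_\lambda y,\pm p_\lambda)\in\mathbf B$ for $y\in B_{Y_\lambda}$.

Suppose that $(x,w)$ belongs to the left side. Then $w$ and $2p_\lambda-w$ lie in $B_U$, so $w=p_\lambda$ by strict convexity. Represent $(x,w)$ as in (2) and (3). Then
$$1=h_\lambda(w)\le\|u\|_q+\sum_\kappa|c_\kappa|\,|h_\lambda(p_\kappa)|.$$
Together with (1) and (3), this forces $z=0$ and $y_\kappa=0$ for all $\kappa\neq\lambda$. Thus $x\in a_\lambda B_{Y_\lambda}$, which proves (4).

Let $\widetilde F$ be any concrete predual of $\widetilde Z$. The left side of (4) is $\sigma(\widetilde Z,\widetilde F)$-compact. By (P2), every $Y_\lambda\times\{0\}$ is weak\* closed, and in particular so is $Z\times\{0\}$. The finite-dimensional space $\{0\}\times U$ is also weak\* closed.

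By (P3), both coordinate projections are weak\* continuous. Hence $\widetilde F=F\oplus H$, where $F=\widetilde F|_{Z}$. By (P2), $F$ is a concrete predual of $Z$, and it is admissible. This proves property 2.

**Step 3: symmetry.**

Let $G$ act on $U$ by $g(e_{g'}\otimes\xi)=e_{gg'}\otimes\xi$. The diagonal action on $Z\oplus U$ preserves $\mathbf B$, so it is isometric on $\widetilde Z$. It carries $F\oplus H$ to $gF\oplus H$. This proves property 3. ∎

## 4. Excluding all but finitely many preduals

Fix a finite group $G$ acting on a nonempty finite set $I$. A *system* is a nonempty countable $G$-set $\Gamma$ with pairwise distinct compact Hausdorff topologies $(\tau_i)_{i\in I}$ such that each map
$$g:(\Gamma,\tau_i)\to(\Gamma,\tau_{gi})$$
is a homeomorphism. From a system $\Gamma$ we construct a larger system $\Gamma'$.

### The set $\Gamma'$

A *block* is a tuple $b=(N,D,(W_i)_{i\in I})$ in which

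- $N\ge1$ is an integer;
- $D\subset\Gamma^N$ is finite and nonempty;
- each $W_i\subset\Gamma^N$ is clopen for the product topology $\tau_i^N$ and is disjoint from $D$.

The sets $W_i$ may be empty. There are countably many blocks. Put $A_b=\bigcap_iW_i$.

A *letter* is a pair $(b,x)$ with $b$ a block as above and $x\in\Gamma^N\setminus D$. It is *active* if $x\in A_b$. A *node* is a finite word of active letters. The empty word $o$ is a node. Define the countable set
$$\Gamma'=\{o,\infty\}\cup\{v(b,x): v\text{ a node},\ (b,x)\text{ a letter}\},$$
where $v(b,x)$ denotes concatenation and $\infty$ is an additional point. This set contains all nodes.

For a node $v$ and a block $b$, define
$$\phi_{v,b}:\Gamma^N\to\Gamma',\qquad
\phi_{v,b}(x)=\begin{cases}v,&x\in D,\\ v(b,x),&x\notin D.\end{cases}$$
Thus $\phi_{v,b}$ sends $D$ to $v$, and sends $A_b$ to nodes one letter longer than $v$.

Let $\Phi$ be the countable family of all maps $\Gamma\to\Gamma'$ obtained from the maps $\phi_{v,b}$ by fixing all variables but one.

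The group $G$ acts diagonally on $\Gamma^N$, and on blocks by
$$gb=\big(N,\,gD,\,(gW_{g^{-1}i})_{i\in I}\big).$$
It acts on letters by $g(b,x)=(gb,gx)$. It acts on $\Gamma'$ letter by letter, fixing $o$ and $\infty$. We have $g\Phi g^{-1}=\Phi$.

### The topologies on $\Gamma'$

**Lemma 4.** *There are topologies $(\tau_i')_{i\in I}$ making $\Gamma'$ a system, such that every $\phi\in\Phi$ is continuous from $\tau_i$ to $\tau_i'$ for every $i$. The family $\Phi$ contains an injective map.*

*Proof.* Fix $i$. We use two kinds of subsets of $\Gamma'$. In both definitions, $N$, $D$ and $W_i$ are the data of the block $b$.

- The *cells* are $\{o\}$ and the nonempty sets $\phi_{v,b}(W_i)$. Since $\phi_{v,b}$ is injective on $W_i$, we give the latter cell the topology of $(W_i,\tau_i^N)$.
- The *petals* are the sets $P_{v,b}=\phi_{v,b}(\Gamma^N\setminus W_i)$, with the quotient topology from $\tau_i^N$. Thus $P_{v,b}$ is $\Gamma^N\setminus W_i$ with the finite set $D$ collapsed to a base point $v$.

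Cells and petals are compact Hausdorff spaces. The cells and the punctured petals $P_{v,b}\setminus\{v\}$ partition $\Gamma'\setminus\{\infty\}$. Every node lies in a cell, because $A_b\subset W_i$.

For a cell $C$, let $\widehat C$ be the union of $C$ and all petals based at nodes of $C$. We identify $\widehat C$ with a subset of the compact Hausdorff space
$$C\times\prod_{\substack{v\in C\text{ a node}\\ b\text{ a block}}}P_{v,b}$$
as follows.

- A point $c\in C$ has first coordinate $c$, and all its petal coordinates are base points.
- A point $y\in P_{v,b}\setminus\{v\}$ has first coordinate $v$ and $(v,b)$-coordinate $y$. Its other petal coordinates are base points.

The image is described by two conditions. First, at most one petal coordinate differs from its base point. Second, if the $(v,b)$-coordinate differs from its base point, then the first coordinate is $v$. Both conditions are closed.

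Hence $\widehat C$ is compact Hausdorff. It contains $C$ and its petals with their given topologies, and each punctured petal is open in it.

The sets $\widehat C$ partition $\Gamma'\setminus\{\infty\}$. Give this set the topology of their disjoint sum. Let $\tau_i'$ be its one-point compactification, with added point $\infty$.

Each $\phi_{v,b}$ is continuous on $W_i$ and on $\Gamma^N\setminus W_i$. These sets are $\tau_i^N$-clopen, so $\phi_{v,b}$ is continuous. Hence every member of $\Phi$ is continuous. An element $g\in G$ maps the cells and petals for $i$ homeomorphically onto those for $gi$, respecting base points. It is therefore a homeomorphism from $\tau_i'$ to $\tau_{gi}'$.

Finally, take a block $b$ with $N=1$, $D$ a singleton, and all $W_i$ empty. Then $\phi_{o,b}\in\Phi$ is injective. It embeds $(\Gamma,\tau_i)$ into $(\Gamma',\tau_i')$ for every $i$, so the topologies $\tau_i'$ are pairwise distinct. ∎

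### The exclusion argument

**Proposition 5.** *Let $F$ and $F'$ be concrete preduals of $\ell_1(\Gamma)$ and $\ell_1(\Gamma')$, respectively. Suppose that $F$ contains the constant function $1$, and that $\phi_*$ is weak\* continuous for these preduals for every $\phi\in\Phi$. Then $F=C(\Gamma,\tau_i)$ for some $i\in I$.*

*Proof.* Let $\rho$, $\rho'$ and $\sigma_i$ be the weak\* topologies given by $F$, $F'$ and $C(\Gamma,\tau_i)$. The set of probability measures on $\Gamma$ is
$$\Big\{\nu\in B_{\ell_1(\Gamma)}:\sum_\gamma\nu(\gamma)=1\Big\}.$$
It is compact and metrizable for $\rho$ and for each $\sigma_i$. Suppose that $F\ne C(\Gamma,\tau_i)$ for every $i$.

**Step 1: one sequence distinguishes $\rho$ from all the $\sigma_j$.**

For each $i$, (P1) gives a function $f_i\in F$ that is not $\tau_i$-continuous. Choose a sequence $\gamma_k^i\to\gamma^i$ in $\tau_i$ with
$$\inf_k|f_i(\gamma_k^i)-f_i(\gamma^i)|>0.$$
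After passing to a subsequence, $(\delta_{\gamma_k^i})_k$ converges for $\rho$ and for every $\sigma_j$. Let $\Delta_{ij}$ be its $\sigma_j$-limit minus its $\rho$-limit. Then $\Delta_{ii}\ne0$.

For each $j$, the set $\{t\in\mathbb R^I:\sum_it_i\Delta_{ij}=0\}$ is therefore a proper subspace. Choose $t$ outside these finitely many subspaces, with all $t_i>0$ and $\sum_it_i=1$. Put
$$\nu_k=\sum_it_i\delta_{\gamma_k^i}.$$
These probability measures have a $\rho$-limit $\mu$ and $\sigma_j$-limits $\mu_j$. All these limits are probability measures, and $\mu_j\ne\mu$ for every $j$.

**Step 2: suitable blocks exist.**

We claim that for every $\theta\in(0,1)$ there is a block $b=(N,D,(W_j)_j)$ such that
$$\mu^{\otimes N}(D)>1-\theta,\qquad
(\nu_{k_1}\otimes\dots\otimes\nu_{k_N})(A_b)>1-\theta\tag{5}$$
for all $k_1,\dots,k_N\ge k_0$, where $k_0$ is fixed below.

Clopen sets separate measures on $(\Gamma,\tau_j)$. So there are $\eta>0$ and $\tau_j$-clopen sets $O_j$ with
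$$|\mu_j(O_j)-\mu(O_j)|\ge3\eta\qquad(j\in I).$$
Choose $k_0$ so that $|\nu_k(O_j)-\mu_j(O_j)|\le\eta$ for all $k\ge k_0$ and all $j$.

Take $N$ with $|I|/(4N\eta^2)<\theta$. For $x\in\Gamma^N$ put
$$s_j(x)=\frac1N\sum_{l=1}^N1_{O_j}(x_l),\qquad
W_j=\{x\in\Gamma^N:|s_j(x)-\mu_j(O_j)|\le2\eta\}.$$
The set $W_j$ is $\tau_j^N$-clopen.

Under any product of probability measures, $s_j$ has variance at most $1/(4N)$. Under $\nu_{k_1}\otimes\dots\otimes\nu_{k_N}$, its mean is within $\eta$ of $\mu_j(O_j)$. Under $\mu^{\otimes N}$, its mean is at distance at least $3\eta$ from $\mu_j(O_j)$. Chebyshev's inequality gives
$$(\nu_{k_1}\otimes\dots\otimes\nu_{k_N})(\Gamma^N\setminus W_j)\le\frac1{4N\eta^2},\qquad
\mu^{\otimes N}(W_j)\le\frac1{4N\eta^2}.$$

Summing over $j$ gives the second inequality in (5), and also $\mu^{\otimes N}(\bigcup_jW_j)<\theta$. Since $\Gamma^N$ is countable, there is a finite set $D$ disjoint from $\bigcup_jW_j$ with $\mu^{\otimes N}(D)>1-\theta$. This proves the claim.

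**Step 3: every node lies in the closed convex hull of the next level.**

Let $Q_m$ be the $\rho'$-closed convex hull of
$$\{\delta_u:u\text{ a node of length }m\}.$$
It is $\rho'$-compact. We claim that
$$\delta_v\in Q_{m+1}\quad\text{for every node }v\text{ of length }m.\tag{6}$$

Fix $\theta\in(0,1)$, take $b$ as in Step 2, and define
$$M(z_1,\dots,z_N)=(\phi_{v,b})_*(z_1\otimes\dots\otimes z_N),\qquad z_l\in\ell_1(\Gamma).$$
The map $M$ is separately continuous from $\rho$ to $\rho'$. Indeed, fix all variables but one and expand the fixed variables in point masses. The resulting operator has the form $\sum_nc_n(\phi_n)_*$, with $\phi_n\in\Phi$ and $\sum_n|c_n|<\infty$. An operator norm limit of weak\* continuous operators is weak\* continuous.

By (5), for $k_1,\dots,k_N\ge k_0$, the probability measure $M(\nu_{k_1},\dots,\nu_{k_N})$ gives mass greater than $1-\theta$ to the nodes of length $m+1$. Hence
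$$M(\nu_{k_1},\dots,\nu_{k_N})\in Q_{m+1}+2\theta B_{\ell_1(\Gamma')}.$$
The right side is $\rho'$-compact. Letting $k_N,\dots,k_1$ tend to infinity one after another shows that it contains $M(\mu,\dots,\mu)$.

The first inequality in (5) gives $\|M(\mu,\dots,\mu)-\delta_v\|\le2\theta$. Thus
$$\operatorname{dist}(\delta_v,Q_{m+1})\le4\theta.$$
The set $Q_{m+1}$ is norm closed and does not depend on $\theta$. This proves (6).

**Step 4: contradiction.**

Apply (P4) to the set $\{\delta_u:u\text{ a node}\}$ in the separable space $\ell_1(\Gamma')$. Its distinct elements are at distance $2$, so some slice is a singleton. That is, there are $f\in F'$, $t\in\mathbb R$ and a node $v$ with
$$\operatorname{Re}f(\delta_v)>t,\qquad \operatorname{Re}f(\delta_u)\le t\quad\text{for all nodes }u\ne v.$$
If $v$ has length $m$, then $\operatorname{Re}f\le t$ on $Q_{m+1}$. This contradicts (6). ∎

## 5. Iteration

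Proposition 5 determines the predual on $\Gamma$, but not the one on $\Gamma'$. We therefore repeat the construction infinitely often.

Start with a system $\Gamma_0$ and put $\Gamma_{k+1}=\Gamma_k'$. Let $\Phi_k$ be the associated family of maps $\Gamma_k\to\Gamma_{k+1}$. Write $\tau_i$ for the $i$-th topology on each $\Gamma_k$, and also for the disjoint sum topology on
$$\Omega=\bigsqcup_{k\ge0}\Gamma_k.$$
Put
$$Z=\ell_1(\Omega),\qquad Z_k=\ell_1(\Gamma_k)\subset Z,\qquad E_i=C_0(\Omega,\tau_i).$$
The $E_i$ are pairwise distinct concrete preduals of $Z$. The group $G$ acts isometrically on $Z$, and $gE_i=E_{gi}$.

Let $\mathcal Y$ consist of the following subspaces, for $k\ge0$ and $\phi\in\Phi_k$:
$$Z_k,\qquad \ell_1(\Omega\setminus\Gamma_k),\qquad
\Big\{z\in Z_k:\sum_\gamma z(\gamma)=0\Big\},\qquad
\{z+\phi_*z:z\in Z_k\}.$$
This family is countable and $G$-invariant.

**Proposition 6.** *The admissible preduals for $\mathcal Y$ are exactly the spaces $E_i$, $i\in I$.*

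*Proof.* Each $E_i$ is admissible, because $\Gamma_k$ is compact and open for $\tau_i$ and the members of $\Phi_k$ are $\tau_i$-continuous.

Conversely, let $F$ be admissible. By (P2), $F_k=F|_{Z_k}$ is a concrete predual of $Z_k$. By (P3), it contains $1$, and $\phi_*:Z_k\to Z_{k+1}$ is weak\* continuous for every $\phi\in\Phi_k$. Proposition 5, applied to $F_k$ and $F_{k+1}$, gives indices $i_k$ with
$$F_k=C(\Gamma_k,\tau_{i_k})\qquad(k\ge0).$$

Take an injective $\phi\in\Phi_k$. Weak\* continuity of $\phi_*$ gives $f\circ\phi\in F_k$ for every $f\in F_{k+1}$. The map $\phi$ is an embedding for $\tau_{i_{k+1}}$. By Tietze's theorem, these functions $f\circ\phi$ therefore exhaust $C(\Gamma_k,\tau_{i_{k+1}})$. So
$$C(\Gamma_k,\tau_{i_{k+1}})\subset C(\Gamma_k,\tau_{i_k}).$$
By (P1) the two spaces are equal. The two topologies are then equal, so $i_{k+1}=i_k$. Denote the common index by $i$.

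By (P3), the coordinate projection $Z\to Z_k$ is $\sigma(Z,F)$-continuous. Hence $F$ contains every function in $C(\Gamma_k,\tau_i)$, extended by zero to $\Omega$. As $k$ varies, these functions span a dense subspace of $E_i$. Thus $E_i\subset F$, and (P1) gives $F=E_i$. ∎

## 6. Proof of Theorem 1

Let $I_j=\mathbb Z/n_j\mathbb Z$, and put
$$I=I_1\sqcup\dots\sqcup I_r,\qquad G=I_1\times\dots\times I_r.$$
The group $G$ acts on $I_j$ by translation by the $j$-th coordinate. Its orbits in $I$ are the sets $I_j$.

Let $S$ be a countably infinite set with compact Hausdorff topologies $\vartheta_1,\dots,\vartheta_r$, to be specified below. Put
$$\Gamma_0=\mathbb N\sqcup I\sqcup S,$$
with $G$ fixing $\mathbb N$ and $S$ pointwise. For $i\in I_j$, let $(\Gamma_0,\tau_i)$ be the disjoint sum of three spaces:

- the one-point compactification $\mathbb N\cup\{i\}$ of the discrete space $\mathbb N$;
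- the finite discrete space $I\setminus\{i\}$;
- the space $(S,\vartheta_j)$.

This is a system. Apply Proposition 6 and then Proposition 3. Identifying $\ell_1(\Omega)\oplus_1\ell_1^d$ with $\ell_1$, we obtain a norm on $\ell_1$ that satisfies the required estimate. Its concrete preduals are exactly the $|I|$ distinct spaces
$$X_i=E_i\oplus\mathbb K^d,\qquad i\in I.$$
Those with indices in the same orbit $I_j$ are isometric.

For $r=1$ this completes the proof, with any choice of $\vartheta_1$. In particular, Corollary 2(1) is proved.

For $r>1$ it remains to choose the $\vartheta_j$ so that different orbits give non-isomorphic spaces. For a countable compact Hausdorff space $K$, let $\operatorname{ht}(K)$ be the least ordinal $\xi$ for which the Cantor–Bendixson derivative $K^{(\xi)}$ is empty. We use the following consequence of the Bessaga–Pełczyński classification [3].

> If $K$ and $K'$ are infinite countable compact Hausdorff spaces and $\operatorname{ht}(K')>\operatorname{ht}(K)\cdot\omega$, then $C(K)$ and $C(K')$ are not isomorphic.

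The complex case follows from the real one, since the real space underlying $C(K;\mathbb C)$ is isomorphic to $C(K\sqcup K;\mathbb R)$.

**Lemma 7.** *In the construction of Lemma 4, if $\operatorname{ht}(\Gamma,\tau_i)\le\omega^\alpha$, then $\operatorname{ht}(\Gamma',\tau_i')\le\omega^{\alpha+1}$.*

*Proof.* The Cantor–Bendixson rank of a point of $\Gamma^N$ is at most the natural (Hessenberg) sum of the ranks of its coordinates. This follows by induction, since all other points in a suitable neighbourhood have a strictly smaller sum. A finite natural sum of ordinals below $\omega^\alpha$ is below $\omega^\alpha$. Thus $\operatorname{ht}(\Gamma^N)\le\omega^\alpha$ for all $N$.

Each punctured petal is open in $\Gamma'$ and homeomorphic to a subspace of some $\Gamma^N$. The $\omega^\alpha$-th derivative of $\Gamma'$ is therefore contained in the union of $\{\infty\}$ and the cells.

Each cell is relatively open in this union and has height at most $\omega^\alpha$. After a further $\omega^\alpha$ derivations, at most $\infty$ remains. Hence
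$$\operatorname{ht}(\Gamma',\tau_i')\le\omega^\alpha\cdot2+1\le\omega^{\alpha+1}.\qquad∎$$

Put $\alpha_j=\omega\cdot(2j)$, and choose $\vartheta_j$ so that $(S,\vartheta_j)$ is homeomorphic to the ordinal interval $[0,\omega^{\omega^{\alpha_j}}]$. For $i\in I_j$ we then have $\operatorname{ht}(\Gamma_0,\tau_i)=\omega^{\alpha_j}+1$. By Lemma 7,
$$\operatorname{ht}(\Gamma_k,\tau_i)\le\omega^{\alpha_j+k+1}\qquad(k\ge0).$$

Let $K_i$ be the one-point compactification of $(\Omega,\tau_i)$ with $d-1$ isolated points added. Then $X_i$ is isomorphic to $C(K_i)$, and
$$\omega^{\alpha_j}<\operatorname{ht}(K_i)\le\omega^{\alpha_j+\omega}+1.$$
If $i\in I_j$ and $i'\in I_{j'}$ with $j<j'$, it follows that
$$\operatorname{ht}(K_i)\cdot\omega\le\omega^{\alpha_j+\omega+1}<\omega^{\alpha_{j'}}<\operatorname{ht}(K_{i'}).$$
So $X_i$ and $X_{i'}$ are not isomorphic. This completes the proof of Theorem 1. ∎
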